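\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newcommand{\SL}{{\rm{SL}}}
\newcommand{\GL}{{\rm{GL}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\G}{\Gamma}
\newcommand{\Oo}{\mathfrak o}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title[Rigidity of actions on spheres and acyclic manifolds]{Global rigidity of actions of general linear groups on homology spheres and acyclic homology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n\ge 3$, then every faithful action of $\GL(n,\Z)$ by homeomorphisms on the $(n-1)$-sphere is semiconjugate to the linear action, up to an automorphism of the group. The semiconjugacy has $\Z/2$-acyclic fibres. The same holds on generalized $\Z/2$-homology spheres and, when $n$ is odd, for every non-trivial action of $\SL(n,\Z)$ on $\RP^{n-1}$. Nothing is assumed about the regularity of the action, its dynamics, or its distance from the linear action. For $n\ge 6$ we also obtain semiconjugacies, off the fixed set, for acyclic manifolds, for rings of $S$-integers, and for faithful actions in any dimension in which reflections have fixed sets of codimension one.
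\end{abstract}

\maketitle

\section{Introduction}

For $n\ge 3$, the smallest sphere on which $\SL(n,\Z)$ has a non-trivial action by homeomorphisms is $\S^{n-1}$, and the smallest Euclidean space is $\R^n$. This was proved by Bridson and Vogtmann \cite{BV}, following Zimmermann's work on smooth actions \cite{Z}. Bridson, Grunewald and Vogtmann \cite{BGV} obtained bounds of this type for other arithmetic groups, and asked whether such groups can act in lower dimensions than their linear representations allow; Ye \cite{Ye} obtained bounds for matrix groups over general rings. Behind this work lies the expectation of the Zimmer Programme that low-dimensional actions of higher-rank lattices are built from algebraic ones. The theorems just quoted confirm this in dimensions where there are no linear actions. They leave untouched the first dimension in which there is something to classify.

\begin{question}
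In the least dimension in which an arithmetic group acts on a sphere or an acyclic manifold, does every action by homeomorphisms come from a linear action?
\end{question}

One cannot ask for a conjugacy, since an orbit of the linear action can be blown up in the manner of Denjoy (see \cite{CINS}). The most that can be true is that there is a \emph{semiconjugacy}, that is, a continuous equivariant map onto the linear sphere.

We prove that this is true for the general linear group. \emph{If $n\ge3$ and $\GL(n,\Z)$ acts faithfully by homeomorphisms on a generalized $\Z/2$-homology sphere $X$ of dimension $n-1$, then there are an automorphism $\theta$ of $\GL(n,\Z)$ and a continuous surjection $\pi\colon X\to\S^{n-1}$, with $\Z/2$-acyclic fibres, such that}
$$\pi(gx)=\theta(g)\,\pi(x)\qquad\text{for all } g\in\GL(n,\Z),\ x\in X.$$
Thus every such action is a blow-up of the linear one. When $n$ is even, the only other actions are those that factor through the determinant. When $n$ is odd, it follows that every non-trivial action of $\SL(n,\Z)$ on $\RP^{n-1}$ is semiconjugate to the projective action or its dual. None of the actions semiconjugate to a linear one preserves a probability measure, so the volume-preserving form of Zimmer's conjecture holds for homeomorphisms in these two cases. For $n\ge 6$ we prove a semiconjugacy theorem that also covers $\R^n$, rings of $S$-integers, and actions in arbitrary dimension in which reflections fix hypersurfaces. The full statement is Theorem~\ref{t:main}. The restriction $n\ge3$ is necessary: $\GL(2,\Z)$ is an amalgam of two finite groups, and bending the linear action gives faithful actions on $\S^1$ in which an elementary matrix is conjugate to an irrational rotation.

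The closest earlier results each need a hypothesis that is absent here. Brown, Fisher and Hurtado \cite{BFH} proved Zimmer's conjecture for smooth actions of $\SL(n,\Z)$, and Brown, Rodriguez Hertz and Wang \cite{BRW2} classified the actions of all lattices in $\SL(n,\R)$ on closed $(n-1)$-manifolds by $C^r$ diffeomorphisms, $r>1$. For homeomorphisms, Connell, Islam, Nguyen and Spatzier \cite{CINS}, extending work of Bowden and Mann \cite{BM}, obtained semiconjugacies for actions of cocompact lattices that are close to a boundary action. There are global semiconjugacy theorems on tori and nilmanifolds \cite{BRW1}, where the fundamental group supplies the linear model, and actions on the circle are understood through the work of Witte \cite{W} and of Deroin and Hurtado \cite{DH}. We know of no previous global semiconjugacy theorem for a higher-rank lattice acting by homeomorphisms on a sphere of dimension greater than one.

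The proof begins, like those in \cite{BV,BGV}, with Smith theory, which shows that the fixed set of each reflection cuts $X$ in two. Each point of $X$ thereby acquires a sign for each of the infinitely many reflections, and we show that these signs determine a ray in $\R^n$. The difficulty is that Smith theory controls how two walls meet only when the reflections generate a finite group, and that finite subgroups cannot even distinguish the linear action from its dual.

Section \ref{s:walls} sets up the signs. In Section \ref{s:gl} we take the concrete case of $\GL(n,\Z)$ acting on a sphere and determine the signs along a circle of fixed points. Section \ref{s:general} gives a general argument that spreads such information over the whole space, one dimension at a time. Section \ref{s:arith} supplies the input for that argument over rings of $S$-integers and in arbitrary dimension, and Section \ref{s:main} draws the conclusions. We stress that reflections are essential to the method: it does not classify the actions of $\SL(n,\Z)$ on $\S^{n-1}$, nor those of torsion-free subgroups.

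\section{Walls and signs}\label{s:walls}

\subsection{Smith theory}
Throughout, $X$ is second countable and is either a generalized $\Z/2$-homology sphere or a $\Z/2$-acyclic $\Z/2$-homology manifold, as in \cite{BV}. We say for short that $X$ is a \emph{sphere} or is \emph{acyclic}; the empty set is a sphere of dimension $-1$. Cohomology is \v Cech cohomology with $\Z/2$ coefficients. Homology manifolds are locally connected, they are manifolds in dimensions at most $2$, and a proper closed subset of a connected one has no compactly supported cohomology in the top dimension (\cite{Bredon}, V.16).

We use the theorems of Smith and Borel in the following form (see \cite{Borel}, especially Chapter XIII, and \cite{BV}, Section 4). Part (2) is Borel's formula applied to $X$ and to $X^{B'}$, and part (3) follows from (1) by duality.

\begin{theorem}\label{Smith}
Let $B$ be a finite elementary abelian $2$-group acting on $X$.
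\begin{enumerate}
\item The fixed set $X^B$ is a sphere if $X$ is a sphere, and is acyclic if $X$ is acyclic.
\item For each non-trivial character $\chi$ of $B$, put $m(\chi)=\dim X^{\ker\chi}-\dim X^B$. For $B'\le B$, the codimension of $X^{B'}$ is the sum of the $m(\chi)$ over the characters that are non-trivial on $B'$.
\item If $X^B$ has codimension $l\ge1$, then $X\sm X^B$ has the cohomology of $\S^{l-1}$.
\end{enumerate}
\end{theorem}

The characters with $m(\chi)>0$ are the \emph{weights} of $B$. Suppose that $X$ is connected. An involution whose fixed set has codimension $0$ acts trivially. If the fixed set has codimension $1$, we call it a \emph{wall} and call the two components of its complement its \emph{sides}. The involution interchanges the sides, for otherwise we could alter it to be the identity on one side and obtain a non-trivial involution whose fixed set has codimension $0$.

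\subsection{Reflections}
Let $\Oo$ be a ring of $S$-integers in a number field $k$, and let $\G$ be the group of $n\times n$ matrices over $\Oo$ of determinant $\pm1$. \emph{We always assume either that $\Oo=\Z$ and $n\ge3$, or that $n\ge6$.} Let $\G_m\le\G$ be the subgroup acting on the first $m$ coordinates only, and $\Lambda_m\cong\G_{n-m}$ the subgroup acting on the last $n-m$ only.

We need some standard facts about the Dedekind domain $\Oo$ (see \cite{Bass}). Finitely generated torsion-free modules are projective, stably free modules are free, and projective modules of rank at least $2$ contain unimodular elements. If $(a_0,\dots,a_l)$ is unimodular and $l\ge2$, then $(a_1,\dots,a_l)$ can be made unimodular by adding multiples of $a_0$; this is the \emph{stable range condition}. Finally, $\SL(l,\Oo)$ is generated by the elementary matrices $e_{ij}(a)$ if $l\ge3$ \cite{BMS} or if $\Oo=\Z$.

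Let $r_i$ change the sign of the basis vector $e_i$, and let $\tau$ interchange $e_1$ and $e_2$. A \emph{reflection} is a conjugate of $r_1$ or of $\tau$. The matrix $e_{12}(1)r_1$ is conjugate to $\tau$, so by taking conjugates and commutators we see that $\G_l$ is generated by reflections if $l\ge3$ or $\Oo=\Z$.

An action of $\G$ on $X$ is a \emph{reflection action} if no element of order $2$ acts trivially and every reflection has a fixed set of codimension $1$. We say that $X$ has \emph{critical dimension} if it is a sphere of dimension $n-1$ or is acyclic of dimension $n$.

\begin{lemma}\label{l:critical}
Suppose that $X$ has critical dimension and that no element of order $2$ in $\G$ acts trivially. Then either the action is a reflection action, or $n$ is even and it becomes one when composed with the automorphism $g\mapsto\det(g)g$.
\end{lemma}

\begin{proof}
A fixed set of a $2$-group has codimension at most $n$. So an elementary abelian subgroup of rank $n$ has exactly $n$ weights, each with $m(\chi)=1$, and they form a basis of its character group.

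The characters of $A=\langle r_1,\dots,r_n\rangle$ correspond to subsets of $\{1,\dots,n\}$, and the set of weights is invariant under permutations. The weights are therefore either the subsets of size $1$ or those of size $n-1$. The latter form a basis only if $n$ is even, and then $g\mapsto\det(g)g$ exchanges the two cases. So we may assume that they have size $1$. In particular $r_1$ has codimension $1$.

Now let $B=\langle\tau,r_1r_2,r_3,\dots,r_n\rangle$. The codimensions of the subgroups of $A\cap B$ show that the weights of $B$ consist of two that are non-trivial on $r_1r_2$, together with one further weight $\chi_j$ non-trivial on $r_j$ for each $j\ge3$. Conjugation by $r_1$ takes $\tau$ to $\tau r_1r_2$, so just one of the first two is non-trivial on $\tau$. By symmetry $\chi_j(\tau)$ is independent of $j$. Hence either $\tau$ has codimension $1$, or it has codimension $2$ in the fixed set $X_3$ of $\langle r_4,\dots,r_n\rangle$.

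In $\GL(3,\Z)$, the matrix $-I$ is a product of three commuting conjugates of $\tau$: take the sign changes, acting on the lattice of integer vectors with even coordinate sum. By Theorem \ref{Smith}(2), codimension modulo $2$ is additive on commuting involutions. As $r_1r_2r_3$ has codimension $3$ in $X_3$, the second possibility does not occur.
\end{proof}

\subsection{Signs}
From now until the end of Section \ref{s:arith} we fix a reflection action. For a finite reflection group, the properties of walls that we need are familiar (compare \cite{Davis}, Chapter 10). We have to choose sides coherently for all of $\G$.

Let $V=\Oo^n$, and let $\G$ act on $V^*\oplus V$ by $g(\xi,v)=(\xi g^{-1},gv)$. A \emph{root} is a pair $c=(\xi,v)$ with $\xi(v)=1$; we write $\xi_c$ for its first component, and put $c_i=(e_i^*,e_i)$. Roots $(\xi,v)$ and $(\xi',v')$ are \emph{orthogonal} if $\xi(v')=\xi'(v)=0$, and their sum is then called a \emph{long root}. The word root on its own never includes long roots. The roots form the orbit of $c_1$, the ordered orthogonal pairs form the orbit of $(c_1,-c_2)$, and so the long roots form the orbit of $c_1-c_2$.

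To $\beta=(\xi,v)$ we attach the reflection $r_\beta$ given by $w\mapsto w-2\xi(w)v$ if $\beta$ is a root, and by $w\mapsto w-\xi(w)v$ if $\beta$ is a long root. It sends $\beta$ to $-\beta$. Let $W_\beta$ be its wall.

\begin{proposition}\label{p:signs}
There are functions $s_\beta\colon X\to\{-1,0,1\}$, indexed by the roots and long roots, with the following properties.
\begin{enumerate}
\item $s_\beta$ is $0$ on $W_\beta$, is $1$ on one side of it, and is $-1$ on the other.
\item $s_{g\beta}(gx)=s_\beta(x)$ for all $g\in\G$, and $s_{-\beta}=-s_\beta$.
\item If $c,c'$ are orthogonal and $s_c(x),s_{c'}(x)\ge0$, then $s_{c+c'}(x)=\max\{s_c(x),s_{c'}(x)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Two distinct commuting reflections generate a group with at least two weights, so their walls meet in codimension at least $2$. Each therefore fixes a point off the wall of the other, and preserves the sides of that wall. In particular the stabilizer $\Lambda_1$ of $c_1$, being generated by reflections, preserves the sides of $W_{c_1}$.

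We claim that the stabilizer $H$ of $\delta=c_1-c_2$ preserves the sides of $W_\delta$. It acts faithfully on $K=\ker\xi_\delta$, which has basis $f=e_1+e_2,e_3,\dots,e_n$, and for $h\in H$ we have $hf-f=2(he_1-e_1)\in 2K$. For $j\ge3$, the group $H$ contains
\begin{equation}\label{e:unip}
e_{1j}(a)e_{2j}(a)\colon e_j\mapsto e_j+af\qquad\text{and}\qquad e_{j1}(a)e_{j2}(a)\colon f\mapsto f+2ae_j .
\end{equation}
Some product of these takes $hf=(1+2a_0,2a_3,\dots,2a_n)$ to $\pm f$. If $n=3$ this is the Euclidean algorithm. If $n\ge4$, use the stable range condition to make $(a_3,\dots,a_n)$ unimodular, then make the first entry $1$, and then clear the others. It follows that $H$ is generated by the elements \eqref{e:unip}, the reflection $r_1\tau r_1$ and the reflections in $\Lambda_2$. These reflections preserve sides. So do the elements \eqref{e:unip}: if $n\ge4$ they are commutators in $H$, and if $n=3$ they are powers of those with $a=1$, each of which is the product of $r_3$ with another reflection in $H$. This proves the claim.

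We can therefore choose $s_{c_1}$ and $s_\delta$ as in (1) and define the other functions by equivariance. Then $s_{-\beta}=-s_\beta$, because $r_\beta$ interchanges the sides of $W_\beta$.

The set $Q=\{s_{c_1}>s_{c_2}\}$ misses $W_\delta$, since $s_{c_1}(\tau x)=s_{c_2}(x)$. Folding along $W_{c_1}$ and $W_{c_2}$ retracts the connected set $X\sm(W_{c_1}\cap W_{c_2})$ onto $Q$. So $Q$ is connected, and we choose $s_\delta$ to be $1$ on it. This gives (3) unless $s_c(x)=s_{c'}(x)=0$. In that case $x$ is fixed by $r_cr_{c'}$, which negates $c+c'$, so $s_{c+c'}(x)=0$.
\end{proof}

By (2) and (3), if $c,c'$ are orthogonal and $s_{c'}(x)=0$, then $s_{c+c'}(x)=s_c(x)$. We write $s_i$ for $s_{c_i}$. The next lemma takes us beyond finite subgroups: it determines infinitely many signs from two.

\begin{lemma}\label{l:shear}
Let $\alpha,c,c'$ be pairwise orthogonal roots, and let $x\in W_\alpha$ satisfy $s_{c+c'}(x)=s_{c-c'}(x)=1$. Then $s_{c+t}(x)=1$ for every $t=(a\xi_\alpha,0)$ with $a\in\Oo$.
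\end{lemma}

\begin{proof}
The root $c'+t$ is orthogonal to both of the roots $c+t$ and $-c+t$. Suppose that $s_{c+t}(x)\le0$. Then $s_{c'+t}(x)=-1$, since otherwise Proposition \ref{p:signs}(3), applied to $-(c+t)$ and $c'+t$, would give $s_{c'-c}(x)\ge0$. Applying it in the same way to $-(c'+t)$ and $-c+t$ gives $s_{-c+t}(x)=-1$. But $r_\alpha$ fixes $x$ and takes $-c+t$ to $-(c+t)$. So $s_{c+t}(x)=1$, a contradiction.
\end{proof}

\subsection{Projections}
For $0\le m\le n$, put
$$X_m=\{x\in X\mid s_j(x)=0\text{ for all }j>m\},\qquad Y_m=X_m\sm X_0 .$$
Each $r_i$ has codimension $1$ and $\langle r_1,\dots,r_n\rangle$ has at least $n$ weights, so any $l$ of the walls $W_{c_i}$ meet in codimension $l$. By Theorem \ref{Smith}(3), $Y_m$ is connected for $m\ge2$, and $Y_m^+=X_m\cap\{s_1=1\}$ is non-empty and connected for $m\ge1$.

The group $\G_m$ preserves $X_m$. The element $r_{m+1}\cdots r_n$ fixes $X_m$ and negates every root or long root supported on the last $n-m$ coordinates, so the signs of all these vanish on $X_m$. Hence \emph{$\Lambda_m$ fixes $X_m$ pointwise if $n-m\ge3$ or $\Oo=\Z$}. In particular $X_0=X^\G$.

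Let $\Phi_m$ be the set of roots supported on the first $m$ coordinates. If $m\ge2$, each $\alpha\in\Phi_m$ equals $gc_m$ for some $g\in\G_m$, and then $W_\alpha\cap Y_m=gY_{m-1}$.

Suppose that $k$ is embedded in $\R$, so that $\G_m$ acts on the sphere $\S^{m-1}$ of rays in $\R^m$; we represent rays by unit vectors. A \emph{projection} on $Y_m$ is a continuous $\G_m$-equivariant map $\pi\colon Y_m\to\S^{m-1}$ such that
\begin{equation}\label{e:proj}
\xi_\beta(\pi(x))>0\ \Longrightarrow\ s_\beta(x)=1
\end{equation}
for all $\beta\in\Phi_m$ and $x\in Y_m$. Its restriction to $Y_{m-1}$ is again a projection, and it sends $Y_1^+$ to $e_1$. If $m<n$, we call $\pi$ \emph{tight} if $\xi_\beta(\pi(x))=0$ whenever $\beta\in\Phi_{m+1}$ and $x\in Y_m\cap W_\beta$. Our goal is a projection on $Y_n$.

\section{The integral general linear group}\label{s:gl}

In this section $\G=\GL(n,\Z)$ with $n\ge3$, and $X$ is a sphere of dimension $n-1$. Then $X_0$ is empty, $Y_1^+$ is a single point $p$, and $C=X_2$ is a circle. The centre of $\GL(2,\Z)$ acts freely on $C$, by a map that we write $x\mapsto -x$.

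The first step decides between the linear action and its dual. Once an elementary matrix is known to have a fixed point on $C$, the argument is a simple instance of the rigidity of Fuchsian actions on the circle (compare \cite{M}).

\begin{lemma}\label{l:circle}
After composing the action with the inverse transpose automorphism if necessary, there is a projection $\pi\colon C\to\S^1$ that is monotone and satisfies \eqref{e:proj} also for the long roots supported on the first two coordinates.
\end{lemma}

\begin{proof}
The group $\SL(2,\Z)$ is generated by the rotation $J$ of order $4$ and the element $U$ of order $6$ with $e_1\mapsto e_1+e_2\mapsto e_2$. Each has $-I$ as a power, so has no fixed point on $C$. Hence $\SL(2,\Z)$ preserves the orientation of $C$.

Let $E=e_{12}(1)$. Lemma \ref{l:shear}, with $(\alpha,c,c')=(c_2,c_1,c_3)$, gives
$$s_1(E^lp)=s_{(e_1^*+le_2^*,\,e_1)}(p)=1\qquad(l\in\Z).$$
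So the $E$-orbit of $p$ lies in the open arc $Y_2^+$, and the orbit of $-p$ lies outside it. The subarc of $Y_2^+$ from $p$ to $Ep$ misses the orbit of $-p$. Its translates under $\langle E\rangle$ therefore miss $-p$, and as their endpoints lie in $Y_2^+$, they are contained in $Y_2^+$. Thus the sequence $E^lp$ is monotone in this arc, and it converges in $C$ to a fixed point $o$ of $E$.

For a primitive vector $w=ge_1$, with $g\in\SL(2,\Z)$, put $o_w=go$. This is well defined because $E$ generates the stabilizer of $e_1$. If $U^2$ acted trivially, we would have $Jo=o_{e_2}=o$, which is impossible. So $U$ acts with order $6$ and is conjugate to a rotation through a sixth of a turn. Hence, for one orientation of $C$, the points $o_w$ with $w=e_1,\ e_1+e_2,\ e_2,\ -e_1,\ -e_1-e_2,\ -e_2$ are distinct and in cyclic order. By equivariance, $(o_w,o_{w+w'},o_{w'})$ is positively ordered for every positive basis $(w,w')$ of $\Z^2$. Every primitive vector arises from $\pm e_1,\pm e_2$ by repeatedly inserting sums of neighbours, so $w\mapsto o_w$ preserves the cyclic order. Since rational rays are dense, there is a unique continuous monotone map $\pi\colon C\to\S^1$ of degree one taking each $o_w$ to the ray of $w$. It is $\SL(2,\Z)$-equivariant.

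The map $r_2\pi r_2$ is also monotone of degree one and $\SL(2,\Z)$-equivariant. It takes $o$ to a fixed point $\pm e_1$ of $E$, so it equals $\pm\pi$. If it equals $\pi$, then $\pi$ is $\GL(2,\Z)$-equivariant. Otherwise $\pi(gx)=\det(g)g\pi(x)$, which says that $J\pi(gx)={}^tg^{-1}J\pi(x)$; in this case we compose the action with the inverse transpose and replace $\pi$ by $J\pi$. Now $\pi(p)$ is fixed by $r_2$, and after changing the sign of $\pi$ if necessary it is $e_1$.

It suffices to check \eqref{e:proj} for $\beta=c_1$ and $\beta=c_1-c_2$. The set $\{\xi_\beta\circ\pi>0\}$ is an arc. It misses $W_\beta$ by equivariance, and it contains $p$, where $s_\beta=1$.
\end{proof}

\begin{lemma}\label{l:tight2}
This projection is tight.
\end{lemma}

\begin{proof}
Let $x\in C$ and $u=\pi(x)$, and let $v\in\Z^2$ be primitive. We claim that there is a constant $T$, equal to $0$ if $u$ is parallel to $v$, such that for all roots $(\xi,v)\in\Phi_3$,
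\begin{equation}\label{e:threshold}
|\xi(u)|>T\ \Longrightarrow\ s_{(\xi,v)}(x)=\sign\xi(u).
\end{equation}
By equivariance we may take $v=e_1$, and we put $T=|u_2|$. Write $\xi=e_1^*+be_2^*+ae_3^*$. The roots $c=(e_1^*+be_2^*,e_1)$ and $c'=(e_2^*,e_2-be_1)$ are orthogonal. If $\xi(u)>T$, then $s_{c\pm c'}(x)=1$ by Lemma \ref{l:circle}, and Lemma \ref{l:shear} with $\alpha=c_3$ gives $s_{(\xi,v)}(x)=1$. If $\xi(u)<-T$, use $-c$ in place of $c$.

Now suppose that $x\in W_\beta$, where $\beta=gc_3$ with $g\in\G_3$. Then $g^{-1}x\in C$, and $u'=g\pi(g^{-1}x)$ satisfies $\xi_\beta(u')=0$. Choose a primitive $v\in\Z^2\cap\ker\xi_\beta$. Applying the claim to $g^{-1}x$ and $g^{-1}v$, we see that \eqref{e:threshold} also holds with $u'$ in place of $u$ and some constant $T'$. Whether or not $u'$ is parallel to $v$, there is a root $(\xi,v)\in\Phi_3$ with $|\xi(u')|>T'$. The sign at $x$ of the root $(\xi+l\xi_\beta,v)$ is then independent of $l\in\Z$. By \eqref{e:threshold}, this forces $\xi_\beta(u)=0$.
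\end{proof}

\begin{proposition}\label{p:vertex}
If $\beta=(\xi,v)$ is any root with $\xi(e_1)>0$, then $s_\beta(p)=1$.
\end{proposition}

\begin{proof}
The group $\Lambda_1$ fixes $p$ and $e_1$. Use it to move $v$ into $\Z^2$, and then use $\Lambda_2$ to arrange that $\beta\in\Phi_3$.

For $c=gc_1$ with $g\in\G_3$, the point $p_c=gp$ depends only on $c$. Call $c=(\zeta,w)\in\Phi_3$ \emph{admissible} if $\xi(w)>0$. Call two admissible roots \emph{linked} if both lie in $h\Phi_2$ for some $h\in\G_3$. In that case the two points lie on the circle $hC$, in the arc on which $\xi(h\pi(h^{-1}x))>0$. This arc misses $W_\beta$ by Lemma \ref{l:tight2}, so $s_\beta$ has the same value at both points.

Both $c_1$ and $\beta$ are admissible, and $s_\beta(p_\beta)=1$. So it is enough to find an admissible root linked to both. Choose a basis $w_2,w_3$ of $\Z e_2+\Z e_3$ with $\xi(w_3)=0$, and then $w\in\Z e_1+\Z w_2$ with $\xi(w)=1$. The basis $(e_1,w_2,w_3)$ links $c_1$ to $(\xi,w)$. Next choose a basis $w_2',w_3'$ of $\Z^3\cap\ker\xi$ with $v-w\in\Z w_2'$. The basis $(w,w_2',w_3')$ links $(\xi,w)$ to $\beta$.
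\end{proof}

\section{A General Argument}\label{s:general}

We return to an arbitrary reflection action, and suppose that $k$ is embedded in $\R$. In the previous section we established the following two properties in a special case.

\begin{enumerate}
\item {\bf Vertex Property.} If $\beta$ is a root with $\xi_\beta(e_1)>0$, then $s_\beta=1$ on $Y_1^+$.
\item {\bf Circle Property.} There is a tight projection on $Y_2$.
\end{enumerate}

\begin{proposition}\label{p:general}
If a reflection action has properties (1) and (2), then there is a projection on $Y_n=X\sm X^\G$.
\end{proposition}

This follows by induction from Lemmas \ref{l:extend} and \ref{l:tight} below.

\begin{lemma}\label{l:components}
Let $\pi$ be a projection on $Y_m$ and let $\xi$ be a linear form on $\R^m$. Then every component $K$ of $\{\xi\circ\pi>0\}$ meets $gY_1^+$ for some $g\in\G_m$.
\end{lemma}

\begin{proof}
This is clear if $m=1$, so let $m\ge2$. The set $K$ is open, by local connectedness. If $\pi$ were constant on $K$, then $K$ would also be closed, and so would be all of $Y_m$, contrary to equivariance. So $\pi$ takes two values on $K$. Some primitive integral form is positive on one and negative on the other, so by \eqref{e:proj} there is $\alpha\in\Phi_m$ for which $s_\alpha$ takes both signs on $K$. Thus $K$ meets $W_\alpha\cap Y_m=gY_{m-1}$, and we apply induction to the form $\xi g$.
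\end{proof}

\begin{lemma}\label{l:extend}
Assume the Vertex Property, and let $1\le m<n$. If there is a tight projection on $Y_m$, then there is a projection on $Y_{m+1}$.
\end{lemma}

\begin{proof}
Let $\pi$ be tight and let $\beta\in\Phi_{m+1}$. Then $s_\beta$ does not vanish on $\{\xi_\beta\circ\pi>0\}\subset Y_m$, so it is constant on each component. By Lemma \ref{l:components} and the Vertex Property, the constant is $1$. Thus \eqref{e:proj} holds on $Y_m$ for all $\beta\in\Phi_{m+1}$.

Say that $u\in\S^m$ is \emph{compatible} with $x\in Y_{m+1}$ if $\xi_\beta(u)\ge0$ for every $\beta\in\Phi_{m+1}$ with $s_\beta(x)=1$. We show that each $x$ is compatible with exactly one $u$.

Let $F\subset\Phi_{m+1}$ be a finite non-empty set of roots whose signs at $x$ are $1$. The set of points of $Y_{m+1}$ at which all of these signs are $1$ is open, non-empty and proper. As $Y_{m+1}$ is connected, this set has a boundary point $y$. We have $s_\beta(y)\ge0$ for all $\beta\in F$, with equality at least once, so $y\in gY_m$ for some $g\in\G_{m+1}$. By the first paragraph, $u=g\pi(g^{-1}y)$ satisfies $\xi_\beta(u)\ge0$ for all $\beta\in F$. Since $F$ was arbitrary and $\S^m$ is compact, some $u$ is compatible with $x$.

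Suppose that $u\ne u'$ are both compatible with $x$. Then $s_\beta(x)=0$ whenever $\xi_\beta$ lies in the non-empty open cone $\{\xi\mid\xi(u)>0>\xi(u')\}$. This cone contains a basis of $(\Z^{m+1})^*$: extend a primitive element of the cone to a basis, and add a large multiple of it to the other members. Pairing this basis with its dual gives roots $gc_1,\dots,gc_{m+1}$, with $g\in\G_{m+1}$, whose signs at $x$ all vanish. So $x\in gX_0=X_0$, which is false.

Compatibility thus defines a $\G_{m+1}$-equivariant map $\pi'\colon Y_{m+1}\to\S^m$. The complement of its graph is the union of the open sets $\{s_\beta=1\}\times\{\xi_\beta<0\}$, and $\S^m$ is compact, so $\pi'$ is continuous. If $\xi_\beta(\pi'(x))>0$, then $s_\beta(x)\ne-1$ by compatibility, and $s_\beta(x)\ne0$ because $r_\beta$ moves $\pi'(x)$. Hence $\pi'$ is a projection.
\end{proof}

\begin{lemma}\label{l:tight}
If $3\le m<n$, then every projection $\pi$ on $Y_m$ is tight.
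\end{lemma}

\begin{proof}
Let $x\in Y_m$ and $u=\pi(x)$, and let $v\in\Oo^m$ be unimodular and not parallel to $u$. We claim that \eqref{e:threshold} holds, for some $T$, for all roots $(\xi,v)\in\Phi_{m+1}$. By equivariance we may assume that $v=e_1$ and $u_3\ne0$. Choose $l\in\Z$ with $lu_3>|u_2|$, and put $T=lu_3$ and $t=(le_3^*,0)$. Write $\xi=\xi'+ae_{m+1}^*$ with $\xi'$ supported on the first $m$ coordinates, and put
$$c=(\xi',e_1),\qquad c'=(e_2^*,\,e_2-\xi(e_2)e_1).$$
The roots $c$ and $c'$ are orthogonal, and for either choice of sign so are $c-t$ and $\pm c'+t$. If $\xi(u)>T$, the last two have sign $1$ at $x$, by \eqref{e:proj}. Hence $s_{c\pm c'}(x)=1$, and Lemma \ref{l:shear} with $\alpha=c_{m+1}$ gives $s_{(\xi,v)}(x)=1$. If $\xi(u)<-T$, use $-c$ in place of $c$.

Now suppose that $x\in W_\beta$ and $\xi_\beta(u)\ne0$, where $\beta=gc_{m+1}$ with $g\in\G_{m+1}$. Put $u'=g\pi(g^{-1}x)$, so that $\xi_\beta(u')=0$. The module $\Oo^m\cap\ker\xi_\beta$ is a summand of rank at least $2$, so it contains two non-parallel unimodular vectors. Let $v$ be one that is not parallel to $u'$; it is not parallel to $u$ either. Then \eqref{e:threshold} holds for $u$, and also for $u'$ with some constant $T'$. Choose a root $(\xi,v)\in\Phi_{m+1}$ with $|\xi(u')|>T'$. The statement for $u'$ shows that the sign of $(\xi+j\xi_\beta,v)$ at $x$ is independent of $j\in\Z$, while the statement for $u$ shows that it takes both values. This is a contradiction.
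\end{proof}

\section{Arithmetic groups}\label{s:arith}

In this section $n\ge6$, the ring $\Oo$ is arbitrary, and $X$ has any dimension. Now $Y_2$ need not be a circle, and no embedding of $k$ in $\R$ is given. We recover both the embedding and properties (1) and (2) from the large group $\Lambda_2$ that fixes $Y_2$. The idea of extracting an ordered ring from separation properties is a classical one in the foundations of geometry.

\subsection{Additivity of signs}
Write $V=V'\oplus V''$, where $V'=\Oo e_1+\Oo e_2$ and $V''$ has basis $f_i=e_{i+2}$; there are at least four $f_i$. We write $\xi=\xi'+\xi''$ and $v=v'+v''$ accordingly. Put $L=V'^*\oplus V'$, and call $(\xi,v)$ a \emph{lift} of $(\xi',v')\in L$.

\begin{proposition}\label{p:order}
For each $y\in Y_2$ there is an odd function $P_y\colon L\to\{-1,0,1\}$ such that:
\begin{enumerate}
\item[(a)] if $P_y(z_1),P_y(z_2)\ge0$, then $P_y(z_1+z_2)=\max\{P_y(z_1),P_y(z_2)\}$;
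\item[(b)] $s_\beta(y)=P_y(z)$ for every root $\beta$ that lifts $z$;
\item[(c)] if $P_y(\xi',v')=0$, then $P_y(a\xi',bv')=0$ for all $a,b\in\Oo$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a lift \emph{generic} if $\xi''$ and $v''$ are unimodular. The group $\Lambda_2$ is transitive on the generic lifts of $z$ that have a given value of $\xi(v)$. Indeed, we may move $v''$ to $f_1$, use the stable range condition to make $\xi''$ unimodular on the span of the other $f_i$, and then move $\xi''$ to $Nf_1^*+f_2^*$, where $N=\xi(v)-\xi'(v')$. Since $\Lambda_2$ fixes $y$, we can define $P_y(z)$ to be the sign at $y$ of any root that is a generic lift of $z$. This function is odd, so $P_y(0)=0$.

Given $z_i=(\xi_i',v_i')$ for $i=1,2$, define lifts $\beta_i$ by
$$v_i''=f_i,\qquad \xi_i''=f_{i+2}^*+\sum_{j=1}^2\bigl(\delta_{ij}-\xi_i'(v_j')\bigr)f_j^* .$$
These are orthogonal generic roots, and the long root $\beta_1+\beta_2$ is a generic lift of $z_1+z_2$. Taking $z_2=0$ and using transitivity, we see that every long root that is a generic lift of $z$ has sign $P_y(z)$ at $y$. For general $z_1,z_2$, Proposition \ref{p:signs}(3) now gives (a).

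Let $\beta=(\xi,v)$ be any root lifting $z$. Write $V''=M\oplus M'$, where $M$ has rank one and contains $v''$. The kernel of $\xi$ on $M'$ is a summand of rank at least $2$, so it contains a unimodular vector $w$. Choose $\eta\in V''^*$ with $\eta(M)=0$ and $\eta(w)=1$. Then $\gamma=(\eta,w)$ is a root orthogonal to $\beta$ with $s_\gamma(y)=0$, and $\beta+\gamma$ is a generic lift of $z$. So $s_\beta(y)=s_{\beta+\gamma}(y)=P_y(z)$, which is (b).

For (c), let $\beta$ be the root lifting $(\xi',v')$ with $v''=f_1$ and $\xi''=Nf_1^*+f_2^*$. By hypothesis $r_\beta$ fixes $y$. The root $\gamma=(f_3^*+af_1^*,\,f_3+bf_2)$ has sign $0$ at $y$, and hence so does $r_\beta\gamma$, which lifts $-2(a\xi',bv')$. Now apply (b) and (a).
\end{proof}

By (a), $P_y(lz)=P_y(z)$ for positive integers $l$, and $P_y(z+z')=P_y(z)$ if $P_y(z')=0$. By (b), $P_{gy}(gz)=P_y(z)$ for $g\in\G_2$, and the function $y\mapsto P_y(z)$ is constant on any connected set on which it does not vanish.

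\subsection{The real place}

\begin{proposition}\label{p:place}
Let $n\ge6$. After composing the action with the inverse transpose automorphism if necessary, there is an embedding $k\to\R$ for which the Vertex and Circle Properties hold.
\end{proposition}

\begin{proof}
On the connected set $Y_2^+$ we have $P_y(e_1^*,e_1)=1$. By (c), $P_y(e_1^*,-e_1)$ does not vanish there, so it is constant. If it is $1$, then $P_y(e_1^*,0)=1$ on $Y_2^+$, by (a). If it is $-1$, then $P_y(0,e_1)=1$ on $Y_2^+$. The inverse transpose interchanges the two summands of $L$, so we may assume that we are in the first case.

Every non-zero $a\in\Oo$ divides a positive integer. So by (c), $P_y(ae_1^*,0)$ does not vanish on $Y_2^+$, and it has a constant value $\varepsilon(a)$ there. Put $\varepsilon(0)=0$. Using $r_1$, and using (c) on the wall, we obtain $P_y(ae_1^*,0)=\varepsilon(a)s_1(y)$ on all of $Y_2$. By equivariance,
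\begin{equation}\label{e:eps}
P_y(a\xi_c,0)=\varepsilon(a)\,s_c(y)\qquad(c\in\Phi_2,\ a\in\Oo,\ y\in Y_2).
\end{equation}

Let $y\in Y_1^+$. By \eqref{e:eps}, the roots $c_2$ and $(e_2^*,e_1+e_2)$ have the same sign at $y$, namely $0$. So by (c) and (a), $P_y$ vanishes on $\Oo e_2^*\oplus V'$. It follows from (b) that
\begin{equation}\label{e:vertex}
s_\beta(y)=\varepsilon(\xi_\beta(e_1))\qquad\text{for every root }\beta .
\end{equation}
Taking $c=(be_1^*+e_2^*,e_2)$ in \eqref{e:eps} now gives $\varepsilon(ab)=\varepsilon(a)\varepsilon(b)$. Together with (a), this says that $\varepsilon$ is the sign function of an ordering of the ring $\Oo$. The ordering extends to $k$, and every ordering of a number field comes from an embedding in $\R$. For this embedding, \eqref{e:vertex} gives the Vertex Property.

The Vertex Property implies that $s_1$ defines a tight projection on $Y_1$, so Lemma \ref{l:extend} provides a projection $\pi$ on $Y_2$. To see that it is tight, let $\beta=(\xi,v)$ be a root and let $y\in Y_2$ satisfy $\xi'(\pi(y))>0$. Choose primitive integral forms $\xi_1,\xi_2$ on $V'$ that are positive at $\pi(y)$ and span a cone with $\xi'$ in its interior. Then $l\xi'=a_1\xi_1+a_2\xi_2$ for some positive integer $l$ and positive $a_i\in\Oo$. By \eqref{e:proj}, \eqref{e:eps} and (a), we have $P_y(\xi',0)=1$. So $s_\beta(y)\ne0$, by (b) and (c). The case $\xi'(\pi(y))<0$ follows on replacing $\beta$ by $-\beta$.
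\end{proof}

\section{Spheres and projective spaces}\label{s:main}

\subsection{The rigidity theorem}
Recall that $\G$ is the group of $n\times n$ matrices of determinant $\pm1$ over a ring of $S$-integers in a number field $k$.

\begin{theorem}\label{t:main}
Let $\G$ act by homeomorphisms on a generalized $\Z/2$-homology sphere or a $\Z/2$-acyclic $\Z/2$-homology manifold $X$. Suppose that the action is faithful, or merely that no element of order $2$ acts trivially, and that one of the following holds:
\begin{enumerate}
\item[(i)] $\G=\GL(n,\Z)$ with $n\ge3$, and $X$ is a sphere of dimension $n-1$;
\item[(ii)] $n\ge6$, and $X$ is a sphere of dimension $n-1$ or is acyclic of dimension $n$;
\item[(iii)] $n\ge6$, and the fixed sets of $r_1$ and $\tau$ have codimension $1$.
\end{enumerate}
Then there are an embedding $k\to\R$, an automorphism $\theta$ of $\G$, and a continuous surjection
$$\pi\colon X\sm X^\G\to\S^{n-1}\qquad\text{with}\qquad\pi(gx)=\theta(g)\pi(x),$$
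which induces an isomorphism on $\Z/2$-cohomology. The automorphism $\theta$ lies in the group generated by the inverse transpose and, if $n$ is even, by $g\mapsto\det(g)g$.

If $X$ is a sphere of dimension $n-1$, then $X^\G$ is empty and every fibre of $\pi$ is $\Z/2$-acyclic, and in particular connected.
\end{theorem}

\begin{proof}
By Lemma \ref{l:critical} we may assume that we have a reflection action. By Section \ref{s:gl} in case (i), and by Proposition \ref{p:place} otherwise, we may assume that it has the Vertex and Circle Properties. Proposition \ref{p:general} then gives a projection $\pi$ on $Y_n=X\sm X^\G$.

The space $Y_n$ has the cohomology of $\S^{n-1}$, by Theorem \ref{Smith}(3). The matrix $-I$ acts freely on it, and $\pi$ intertwines this involution with the antipodal map. As in the Borsuk--Ulam theorem, comparing the Gysin sequences of the two double covers shows that $\pi$ is an isomorphism on cohomology. In particular it is onto.

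Now let $X$ be a sphere of dimension $n-1$, so that $Y_n=X$. Folding along the walls $W_{c_i}$ retracts $X$ onto the proper closed subset $\Delta=\{s_1\ge0,\dots,s_n\ge0\}$, which is therefore acyclic. If $g\in\GL(n,\Z)$ and $\sigma\subset\S^{n-1}$ is the simplex spanned by the columns of $g$, then \eqref{e:proj} gives
$$\pi^{-1}(\operatorname{int}\sigma)\subset g\Delta\subset\pi^{-1}(\sigma).$$

Suppose that $u\in\S^{n-1}$ is not a rational ray. We claim that it lies in the interior of arbitrarily small simplices of this kind. Let $D$ be the smallest rational subspace containing $u$, of dimension $l\ge2$. Fix integer vectors $v_{l+1},\dots,v_n$, with directions close to $u$, that project to a basis of $\Z^n/(D\cap\Z^n)$. Every rational simplicial cone has a subdivision into unimodular cones (\cite{Fulton}, Section 2.6), and $u$ lies in no proper rational subspace of $D$. So there are bases $w_1,\dots,w_l$ of $D\cap\Z^n$, with directions arbitrarily close to $u$, in which $u$ has positive coordinates. As these directions tend to $u$, the length of $w_1$ tends to infinity. The basis
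$$w_1-(v_{l+1}+\dots+v_n),\ w_2,\dots,w_l,\ v_{l+1},\dots,v_n$$
then spans a small simplex with $u$ in its interior, as claimed. It follows that $\pi^{-1}(u)$ is the intersection of a decreasing sequence of translates of $\Delta$, and it is acyclic by the continuity of \v Cech cohomology.

If $u$ is rational, there are arbitrarily small closed balls $B$ about $u$ whose boundaries contain no rational ray. By the Vietoris--Begle theorem, $\pi$ is an isomorphism on cohomology over $\partial B$. Compare the Mayer--Vietoris sequence of $B$ and the complementary closed ball with that of their preimages. The five lemma shows that $\pi^{-1}(B)$ is acyclic, and hence so is $\pi^{-1}(u)$.
\end{proof}

\subsection{Actions that are not assumed faithful}
The following lemma is a variant of the arguments in \cite{Z,BV}.

\begin{lemma}\label{l:kernel}
Let $\GL(n,\Z)$, $n\ge3$, act on a sphere $X$ of dimension $n-1$, with $\SL(n,\Z)$ acting non-trivially. If an element $g$ of order $2$ acts trivially, then $n$ is odd and $g=-I$.
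\end{lemma}

\begin{proof}
Suppose not. We first show that $r_1r_2$ acts trivially. Every involution in $\GL(n,\Z)$ is conjugate to a signed permutation matrix. If it is not central, its commutator with a suitable sign change or transposition is some $r_ir_j$ with $i\neq j$. If $g=-I$ and $n$ is even, then the weights of $\langle r_1,\dots,r_n\rangle$ form a permutation-invariant family of at most $n$ subsets of even size. The only possible weight is then the determinant, and again $r_1r_2$ acts trivially.

The normal closure of $r_1r_2$ contains all the $r_ir_j$ and $e_{ij}(2)$, and these generate the kernel of $\SL(n,\Z)\to\SL(n,\Z/2)$. So the simple group $\SL(n,\Z/2)$ acts faithfully on $X$. It contains a subgroup $(\Z/2)^{n-1}$ whose normalizer is transitive on the non-trivial characters. Thus $2^{n-1}-1\le n$, which forces $n=3$. But finite groups of homeomorphisms of $\S^2$ embed in ${\rm O}(3)$, and $\SL(3,\Z/2)$ does not.
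\end{proof}

\begin{corollary}\label{c:all}
Let $n\ge3$.
\begin{enumerate}
\item If $n$ is even, then every action of $\GL(n,\Z)$ by homeomorphisms on a generalized $\Z/2$-homology sphere of dimension $n-1$ either factors through the determinant or is semiconjugate, up to an automorphism, to the linear action on $\S^{n-1}$.
\item If $n$ is odd, then every non-trivial action of $\SL(n,\Z)$ by homeomorphisms on $\RP^{n-1}$ is semiconjugate to the projective action or its dual.
\end{enumerate}
In both cases the semiconjugacy has $\Z/2$-acyclic fibres.
\end{corollary}

\begin{proof}
Part (1) follows from Lemma \ref{l:kernel} and Theorem \ref{t:main}. In (2), the antipodal map of $\S^{n-1}$ reverses orientation, so each homeomorphism of $\RP^{n-1}$ has a unique orientation-preserving lift. Letting $-I$ act as the antipodal map, we obtain an action of $\GL(n,\Z)=\SL(n,\Z)\times\{\pm I\}$ on $\S^{n-1}$. By Lemma \ref{l:kernel}, Theorem \ref{t:main} applies. The map $\pi$ commutes with the antipodal map, so it descends to $\RP^{n-1}$, with the same fibres.
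\end{proof}

\begin{corollary}\label{c:measure}
In Theorem \ref{t:main}, every invariant Borel probability measure on $X$ is concentrated on $X^\G$. In Corollary \ref{c:all}, if the action preserves a Borel probability measure, then $\SL(n,\Z)$ acts trivially.
\end{corollary}

\begin{proof}
Otherwise the semiconjugacy would yield a non-zero finite $\SL(n,\Z)$-invariant measure on the linear sphere or projective space. By Poincar\'e recurrence for $e_{ij}(1)$, such a measure is concentrated on the hyperplane $u_j=0$ for every $j$, which is absurd.
\end{proof}

\section{Questions}

An involution in $\SL(n,\Z)$ that acts non-trivially on $\S^{n-1}$ has a fixed set of codimension at least $2$, so there are no walls and our construction cannot start.

\begin{question}
For $n\ge3$, is every non-trivial action of $\SL(n,\Z)$ by homeomorphisms on $\S^{n-1}$ semiconjugate to the linear action or its dual?
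\end{question}

The same difficulty arises for ${\rm Sp}(2n,\Z)$ acting on $\S^{2n-1}$, the critical case left by \cite{BGV}.

When there are walls, the main use that we make of the homology of $X$ is to ensure that the sets $Y_m$ and $Y_m^+$ are connected. This may not be necessary.

\begin{question}
Let $n\ge3$, and suppose that $\GL(n,\Z)$ acts faithfully on a connected manifold $M$ so that the fixed set of every reflection separates $M$. Does the complement of the global fixed set admit a semiconjugacy to the linear action on $\S^{n-1}$ or to its dual?
\end{question}

\end{document}
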